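# Adams, Wirthmüller and tom Dieck theorems for reductive groups and gerbes in motivic homotopy theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Wirthmüller and Adams isomorphisms in genuine equivariant motivic homotopy theory for all reductive groups in characteristic zero. We prove the tom Dieck splitting for all such groups over an algebraically closed field. The twists are invertible spectra that are in general not Thom spectra. We also prove, in every characteristic, that the Adams transformation of a proper étale morphism of stacks is invertible. This answers a question of Bachmann.

## 1. Introduction

The Wirthmüller isomorphism, the Adams isomorphism and the tom Dieck splitting hold for every compact Lie group. In the genuine motivic categories $\mathrm{SH}^G$ of Hoyois, the following was known.

- Hoyois [Ho, §1.4.1] proved the Wirthmüller isomorphism when $G/H$ is proper, and the Adams isomorphism for free spectra induced from such $H$. He noted that his maps are not isomorphisms in general. For abelian groups this covers only subgroups of finite index; see also [AP, §2.1].
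- Gepner and Heller [GH] proved the Adams isomorphism and the tom Dieck splitting for finite constant groups of invertible order.
- Bachmann [Ba, §1.4] asked whether the Adams transformation is invertible for every proper étale morphism of linearly scalloped stacks. He called the Deligne–Mumford case the *Adams hypothesis*.

To my knowledge Bachmann's question has remained open, and no general form of the three theorems was known for groups of positive dimension.

Let $k$ be a field of characteristic zero. Reductive groups need not be connected. Let $N\lhd G$ be reductive $k$-groups and put $Q=G/N$. The group $G\times_QG$ acts on $N$ by $(g,g')\cdot n=gng'^{-1}$. Define
$$S_{N\lhd G}=(\Sigma^\infty N_+)^{N\times 1}\in \mathrm{SH}^G(k),\qquad S_G=S_{G\lhd G}.$$

**Theorem A (Wirthmüller).** *The spectrum $S_{N\lhd G}$ is invertible. For every reductive subgroup $H\subset G$ and every $E\in\mathrm{SH}^H(k)$ there is a natural equivalence*
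$$\mathrm{Ind}_H^G E\simeq \mathrm{Coind}_H^G\big(S_G|_H\otimes S_H^{-1}\otimes E\big).$$
*If $G$ is finite, then $S_G\simeq\mathbf 1$. If $G$ is connected and split, with split maximal torus $T$ of rank $r$ and Borel subgroup $B\supset T$, then $S_G|_T\simeq S^{r,r}\otimes S^{\mathfrak g/\mathfrak b}$.*

Thus the twist for $\mathbb G_m$ is $S^{1,1}$, whereas the adjoint Thom sphere is $S^{2,1}$. Free spectra and the quotient functor $\pi_\#$ in the next theorem are defined in §4.

**Theorem B (Adams).** *Let $\mathcal Y$ be a quotient stack with a morphism to $BQ$, and let $\pi:\mathcal Y\times_{BQ}BG\to\mathcal Y$ be the projection. For $\pi$-free $E$ there is a natural equivalence $\pi_\#(S_{N\lhd G}\otimes E)\simeq\pi_*E$. In particular, for $N$-free $G$-spectra,*
$$(S_{N\lhd G}\otimes E)/N\simeq E^N.$$

Write $WH=N_G(H)/H$. Write $E_{hW}=(\mathbf EW_+\otimes E)/W$ for the geometric homotopy orbits.

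**Theorem C (tom Dieck).** *Suppose every conjugacy class of reductive subgroups of $G_{\bar k}$ has a member $H$ defined over $k$. Then for every pointed motivic $G$-space $X$ over $k$,*
$$(\Sigma^\infty X)^G\simeq\bigoplus_{(H)}\big(S_{WH}\otimes\Sigma^\infty X^H\big)_{hWH},$$
*where the sum runs over these classes.*

The hypothesis holds for every $G$ if $k=\bar k$. It holds over every $k$ for split tori and finite constant groups. For a split torus $T$ we obtain an additive isomorphism
$$[\mathbf 1,\mathbf 1]_{\mathrm{SH}^T(k)}\cong\bigoplus_{H\subset T}K^{MW}_{\dim T/H}(k).\tag{1}$$

The last theorem has no restriction on the characteristic.

**Theorem D.** *For every proper étale morphism $\pi$ of linearly scalloped stacks, the Adams transformation $\pi_\#E\to\pi_*E$ is an equivalence for all free $E$.*

In particular the Adams hypothesis holds. It was the one hypothesis in Bachmann's motivic Guillou–May theorem for general tame Deligne–Mumford stacks [Ba, §1.1].

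**Method.** Sanders [Sa] observed that fixed points preserve compactness on a tensor ideal, the *compactness locus*, and that on this ideal the Adams isomorphism is a formal Wirthmüller isomorphism. His argument takes the tom Dieck splitting and the classical twist as inputs, and neither is available here. We show directly that free spectra lie in the compactness locus. Applied to $N_+$, this forces $S_{N\lhd G}$ to be invertible, which yields an Adams transformation. To prove that it is invertible, we compactify free quotients by stacks that are representable over the classifying stack of a torus, and apply a contraction principle.

## 2. Conventions and cited results

A *quotient stack* is $[X/G]$, where $G$ is a linearly reductive subgroup scheme of $\mathrm{GL}_n$ over an affine scheme and $X$ is $G$-quasi-projective. Such stacks have the resolution property. A *stack* is a linearly scalloped stack [KR, App. A], so it is Nisnevich-locally a quotient stack. Quasi-projective morphisms are representable and finitely presented. A *variety* is a smooth quasi-projective $k$-scheme. We write $X_+$ for $\Sigma^\infty X_+$.

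We use the following foundations [Ho, KR].

**(F1)** Every morphism $f$ gives an adjunction $f^*\dashv f_*$, with $f^*$ symmetric monoidal and $f_*$ colimit-preserving. If $f$ is smooth, and affine or quasi-projective, then $f^*$ has a left adjoint $f_\#$. It satisfies the projection formula and arbitrary base change. Nisnevich covers are conservative. The category $\mathrm{SH}^G(X)=\mathrm{SH}([X/G])$ is generated by the compact objects $S^{-V}\otimes X'_+$, with $V$ a representation and $X'$ smooth over $X$.

**(F2)** Localization and homotopy purity hold. Pullback along an affine bundle is fully faithful. Every quasi-projective stack over a quotient stack $\mathcal Y$ carries an affine bundle whose total space is affine over $\mathcal Y$ (Jouanolou's device).

**(F3)** Quasi-projective morphisms $g$ have functors $g_!$ with $(gh)_!\simeq g_!h_!$. We have $g_!\simeq g_*$ for projective $g$, and $g_!\simeq g_\#(S^{-T_g}\otimes-)$ for smooth $g$. For any morphism $\pi$ there are base change equivalences $\pi^*g_!\simeq g'_!\pi^*$, compatible with these three identifications.

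In (F3), $\pi$ need not be representable. The functors and identifications are built from smooth $\#$-pushforwards and closed pushforwards, and $\pi^*$ commutes with both (compare [CD, §2.4]).

We also use the formal Wirthmüller theorem [BDS], as stated in [Sa, Thm. 1.1].

**(F4)** Let $f^*$ be a coproduct-preserving tensor-triangulated functor between rigidly-compactly generated categories, with adjoints $f^*\dashv f_*\dashv f^\times$. Put $\omega_f=f^\times\mathbf 1$. If $f^*$ has a left adjoint $f_\#$, then $f_\#\simeq f_*(\omega_f\otimes-)$ and $\underline{\mathrm{Hom}}(\omega_f,\omega_f)\simeq\mathbf 1$.

Over $k$ we use functorial resolution of singularities. By also blowing up boundary strata in order of increasing dimension, we may take any resolved boundary to be a normal crossings union of smooth *invariant* divisors $D_1,\dots,D_r$.

The following is well known.

**Lemma 2.1.** *For reductive $G$, the category $\mathrm{SH}^G(k)$ is rigidly-compactly generated.*

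*Proof.* The unit is compact, so it suffices to show that $X_+$ is dualizable for each $G$-variety $X$. Write $X=\bar X\setminus\bigcup_{i\le r} D_i$ with $\bar X$ smooth projective. We show by induction on $r$ that $\mathrm{Th}_X(\mathcal V)$ is dualizable for every equivariant vector bundle $\mathcal V$ on $\bar X$. For $r=0$ this is Atiyah duality [Ho]. Otherwise put $X'=\bar X\setminus\bigcup_{i<r}D_i$ and use the purity cofibre sequence
$$\mathrm{Th}_X(\mathcal V)\to \mathrm{Th}_{X'}(\mathcal V)\to \mathrm{Th}_{X'\cap D_r}(\mathcal V\oplus\nu_{D_r}).\qquad\square$$

## 3. The dualizing sphere

Let $\pi:\mathcal X\to\mathcal Y$ be a smooth morphism with smooth affine diagonal $\delta$. Let $p_1,p_2:\mathcal X\times_{\mathcal Y}\mathcal X\to\mathcal X$ be the projections.

**Definition.** Suppose $\delta_\#\mathbf 1$ is dualizable. A *dualizing datum* for $\pi$ is an invertible $S\in\mathrm{SH}(\mathcal X)$ together with an equivalence
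$$p_2^*S\otimes(\delta_\#\mathbf 1)^\vee\simeq\delta_\#\mathbf 1 .$$

Precomposing with the dual of the counit $\delta_\#\mathbf 1\to\mathbf 1$ gives a map $t:p_2^*S\to\delta_\#\mathbf 1$. Dualizing data are stable under base change in $\mathcal Y$. If $\pi$ is proper étale, then $\delta$ is finite étale, and $\delta_*\simeq\delta_\#$ gives a datum with $S=\mathbf 1$.

Given any morphism $h:\mathcal Z\to\mathcal X$, let $q:\mathcal X\times_{\mathcal Y}\mathcal Z\to\mathcal Z$ be the projection and $s=(h,\mathrm{id})$ its section. Then $s$ is a base change of $\delta$. So $t$ induces, for $F\in\mathrm{SH}(\mathcal Z)$, a map
$$t_F:q^*(h^*S\otimes F)\to s_\#\mathbf 1\otimes q^*F\simeq s_\#F .$$

**Lemma 3.1.** *There is a natural equivalence $s_\#F\simeq s_*(h^*S\otimes F)$. The adjoint $h^*S\otimes F\to q_*s_\#F$ of $t_F$ is an equivalence.*

*Proof.* Since $s_\#\mathbf 1$ is dualizable, the projection formula gives $(s_\#\mathbf 1)^\vee\otimes-\simeq s_*s^*$. Hence
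$$s_\#F\simeq(s_\#\mathbf 1)^\vee\otimes q^*(h^*S\otimes F)\simeq s_*s^*q^*(h^*S\otimes F).$$
Under this equivalence $t_F$ is the unit of $s^*\dashv s_*$. Both claims follow from $qs=\mathrm{id}$. $\square$

In particular, any dualizing datum has $S\simeq p_{2*}\delta_\#\mathbf 1$.

**Proposition 3.2.** *The morphism $BG\to BQ$ has a dualizing datum with $S=S_{N\lhd G}$.*

*Proof.* Here $\delta:BG\to B(G\times_QG)$ is smooth and affine with fibre $N$, and both groups are reductive. By Lemma 2.1 and (F4), $\delta_\#\mathbf 1\simeq\delta_*\omega$ with $\omega=\omega_\delta$. Applying $p_{2*}$ gives
$$\omega\simeq p_{2*}\delta_\#\mathbf 1=S_{N\lhd G}.$$

The key point is that $p_{2*}$ preserves compactness on the localizing tensor ideal $\mathcal I$ generated by $\delta_\#\mathbf 1$. For $A\in\mathcal I$, the functor $\mathrm{Map}(A,p_2^*-)$ is corepresentable, say by $p_{2\#}A$. Indeed this holds for $A=\delta_\#F$, and these objects generate $\mathcal I$ under colimits. If $A$ is compact, then so is $p_{2\#}A$.

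Let $E\in\mathcal I$ be compact. Then $E^\vee\in\mathcal I$, because it is a retract of $E^\vee\otimes E\otimes E^\vee$. Naturally in compact $C$ we have
$$\mathrm{Map}(C,p_{2*}E)\simeq \mathrm{Map}(E^\vee,p_2^*C^\vee)\simeq \mathrm{Map}\big(C,(p_{2\#}E^\vee)^\vee\big).$$
So $p_{2*}E\simeq(p_{2\#}E^\vee)^\vee$ is compact.

Taking $E=\delta_\#\mathbf 1$ shows that $\omega$ is compact, hence dualizable. By (F4), $\omega^\vee\otimes\omega\simeq\mathbf 1$, so $\omega$ is invertible. Finally,
$$\delta_\#\mathbf 1\simeq\delta_*\delta^*p_2^*\omega\simeq(\delta_\#\mathbf 1)^\vee\otimes p_2^*\omega.\qquad\square$$

The definition of $S_G$ is modelled on Klein's dualizing spectrum of a topological group [Kl].

## 4. The Adams transformation

Let $\pi:\mathcal X\to\mathcal Y$ have a dualizing datum. A *chart* is a smooth morphism $a:\mathcal Z\to\mathcal X$ such that $b=\pi a$ is smooth and quasi-projective. The *$\pi$-free* objects form the localizing subcategory generated by all $a_\#F$, with $a$ a chart. It is a tensor ideal. If $\mathcal Y$ is a quotient stack, then by (F2) it is generated using only charts with $b$ affine. For $BG\to BQ$ it is the ideal generated by the affine $G$-varieties on which $N$ acts freely.

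For free $E$, the functor $\mathrm{Map}(E,\pi^*-)$ is corepresented by an object $\pi_\#E$, and $\pi_\#a_\#=b_\#$. The functor $\pi_\#$ preserves colimits and commutes with base change, as one checks on generators.

Apply $p_{1\#}$ to $t\otimes p_2^*E$. This gives
$$\pi^*\pi_\#(S\otimes E)\simeq p_{1\#}p_2^*(S\otimes E)\longrightarrow p_{1\#}\delta_\#E\simeq E .$$
Its adjoint is the *Adams transformation*
$$\mathrm{Ad}_E:\pi_\#(S\otimes E)\to\pi_*E .$$
For proper étale $\pi$ this is the norm map, defined through the diagonal, that is considered in [GH, Ba].

Let $a$ be a chart, and let $q,s$ be as in §3 for $h=a$. Let $b':\mathcal X\times_{\mathcal Y}\mathcal Z\to\mathcal X$ be the projection, so that $b's=a$. Base change and the projection formula identify $t\otimes p_2^*a_\#F$ with $(\mathrm{id}\times a)_\#t_F$. Therefore $\mathrm{Ad}_{a_\#F}$ is the composite
$$b_\#(a^*S\otimes F)\xrightarrow{\ \sim\ }b_\#q_*s_\#F\xrightarrow{\ \mathrm{Ex}\ }\pi_*b'_\#s_\#F .\tag{2}$$
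The first map is invertible by Lemma 3.1. The second is the mate of $\pi^*b_\#\simeq b'_\#q^*$. This reduction to an exchange map is described for finite groups in the introduction of [GH]. We now attack that map directly.

## 5. Envelopes

In this section $\mathcal Y$ is a quotient stack.

A morphism of stacks over $\mathcal Y$ is a *monodromic torsor* if it has the form $L^\circ\to\mathcal M$, where:

- $L^\circ$ is the complement of the zero section in a line bundle $L$ on $\mathcal M$;
- there is a homomorphism $\lambda:\mathbb G_m\to\mathrm{Aut}(\mathrm{id}_{\mathcal M})$ over $\mathcal Y$ that acts on $L$ with a constant weight $m\ne0$.

A morphism is *elementary* if it is a composite of projective morphisms and monodromic torsors. Both notions are stable under arbitrary base change in $\mathcal Y$. For a split torus $T$, the section $\sigma:\mathcal Y\to\mathcal Y\times BT$ is elementary.

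The next argument goes back to Springer [Sp].

**Lemma 5.1 (contraction).** *Let $L^\circ\to\mathcal M$ be a monodromic torsor, with projection $p:L\to\mathcal M$ and zero section $i$. Then $p_*K\to i^*K$ is an equivalence for all $K\in\mathrm{SH}(L)$.*

*Proof.* By localization it suffices to show that $i^*K=0$ implies $p_*K=0$. We may assume $m>0$. Let $K_1$ be the pullback of $K$ to $\mathbb A^1\times L$. Put
$$P=\mathrm{id}_{\mathbb A^1}\times p,\qquad \mu(z,v)=(z,z^mv),$$
and let $u:\mathbb G_m\times L\to\mathbb A^1\times L$ be the inclusion.

The two maps $\mathbb G_m\times L\to L$ sending $(z,v)$ to $v$ and to $z^mv$ are isomorphic via $\lambda(z)$. Hence $u^*\mu^*K_1\simeq u^*K_1$. Also $\mu^*K_1$ vanishes at $z=0$. So $\mu^*K_1\simeq u_\#u^*K_1$. Since $P\mu=P$, we obtain an endomorphism
$$\varepsilon:\ P_*K_1\to P_*\mu_*\mu^*K_1\simeq P_*u_\#u^*K_1\to P_*K_1 .$$
It is invertible over $\mathbb G_m$.

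By smooth base change, $P_*K_1$ is the pullback of $p_*K$ to $\mathbb A^1\times\mathcal M$. By localization, $P_*u_\#u^*K_1$ is the fibre of the restriction map from this pullback to $z=0$. It therefore vanishes at $z=0$, and so $\varepsilon$ is zero at $z=0$.

By homotopy invariance, $\varepsilon$ is pulled back from an endomorphism of $p_*K$. That endomorphism is zero (set $z=0$) and invertible (set $z=1$). Thus $p_*K=0$. $\square$

Let $g$ be a morphism of quasi-projective stacks over $\mathcal Y\times BT$. Primes denote base change along $\pi$, and we write $\pi$ also for its base changes. Let
$$\mathrm{Ex}_g:g_!\pi_*\to\pi_*g'_!$$
be the mate of the equivalence in (F3). These maps are compatible with composition. For smooth $g$ they agree, up to the Thom twist, with the exchange map in (2).

Let $j$ be an open immersion with closed complement $i$. By smooth base change and localization,
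$$\mathrm{Ex}_j\text{ is invertible on }K\iff i^*\pi_*j'_!K=0.\tag{3}$$

**Lemma 5.2.** *If $g$ is elementary, then $\mathrm{Ex}_g$ is invertible.*

*Proof.* For projective $g$ it is the equivalence $g_*\pi_*\simeq\pi_*g'_*$. A monodromic torsor is the open immersion $L^\circ\subset\mathbb P(L\oplus\mathcal O)$ followed by a projective morphism. Condition (3) can be checked on the two open substacks $L$ and $L^{-1}$. For $j:L^\circ\subset L$, Lemma 5.1 for $L$ and for $L'$ gives
$$i^*\pi_*j'_!K\simeq p_*\pi_*j'_!K\simeq\pi_*p'_*j'_!K=0 .$$
The same argument applies to $L^{-1}$. $\square$

**Definition.** An *envelope* of a chart $a:\mathcal Z\to\mathcal X$ consists of:

- an open immersion $j:\mathcal Z\to\mathcal W$ and a morphism $h:\mathcal W\to\mathcal X$ with $hj=a$;
- a torsor $\tau:\mathcal W\to BT$ under a split torus, trivial on $\mathcal Z$.

We require that $c=(\pi h,\tau):\mathcal W\to\mathcal Y\times BT$ be elementary.

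Envelopes are stable under base change in $\mathcal Y$.

**Proposition 5.3.** *If $a$ has an envelope, then $\mathrm{Ad}_{a_\#F}$ is invertible for every $F$.*

*Proof.* By (2) we must show that $\mathrm{Ex}_b$ is invertible on $s_\#F$ for all $F$. The Thom twist is absorbed into $F$.

Let $\bar s=(h,\mathrm{id})$ be the section over $\mathcal W$. Then $j'_!s_\#F\simeq\bar s_\#j_!F$. By Lemma 3.1,
$$\pi_*j'_!s_\#F\simeq h^*S\otimes j_!F .$$
This vanishes outside $\mathcal Z$, so $\mathrm{Ex}_j$ is invertible on $s_\#F$ by (3).

Now $cj\cong\sigma b$, and $\mathrm{Ex}_c$ and $\mathrm{Ex}_\sigma$ are invertible by Lemma 5.2. Hence $\sigma_!\mathrm{Ex}_b$ is invertible on $s_\#F$. Finally $\sigma_!$ is conservative, because $\sigma^*\sigma_\#\simeq T_+\otimes-$ has the identity functor as a retract. $\square$

We will build envelopes with the following lemma.

**Lemma 5.4.** *Let $\mathcal Y$ be noetherian and $M\to\mathcal Y$ projective. Let $Z\to M$ be affine of finite type, with an action of $T=\mathbb G_m^r$ over $M$. Suppose the stabilizers are finite and $Z/\!/T=M$. Then $[Z/T]\to\mathcal Y\times BT$ is elementary.*

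*Proof.* Let $Z_1=Z/\!/\mathbb G_m$ be the quotient by the first factor, and write $Z=\mathrm{Spec}_{Z_1}\bigoplus_n\mathcal A_n$. All orbits have dimension one, so each geometric fibre of $Z\to Z_1$ is a single orbit.

Work smooth-locally on $Z_1$. No point of $Z$ is fixed, so at each point some homogeneous function of nonzero degree does not vanish. Its zero locus is invariant and hence has closed image in $Z_1$. So the function is a unit over a neighbourhood of the image of the point.

It follows that for sufficiently divisible $m>0$, the module $\mathcal A_m$ is locally generated by a unit. Thus $Z/\!/\mu_m\to Z_1$ is the complement of the zero section in a $T$-equivariant line bundle. The first factor of $T$ acts trivially on $Z_1$ and with weight $\pm m$ on this bundle. So $[Z/T]\to[Z_1/T]$ is a finite morphism followed by a monodromic torsor.

The remaining factors act on $Z_1$ with finite stabilizers. Repeating the argument, we reach $M\times BT$, which is projective over $\mathcal Y\times BT$. $\square$

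## 6. Proof of Theorem D

In [Ba] the free objects are generated by smooth quasi-affine $\mathcal X$-stacks that are representable over $\mathcal Y$. These are quasi-affine over $\mathcal Y$ [Ba, §2.2]. The Adams transformation commutes with étale base change. So we may assume that $\mathcal Y$ is a quotient stack, and then the two notions of freeness agree.

By Proposition 5.3 it suffices to find an envelope for each chart $a$ with $\pi a$ affine. Such an $a$ is itself affine.

**Reductions.** The morphism $\pi$ is a gerbe followed by a finite étale morphism [Ba, §2.2]. An envelope relative to the gerbe is also an envelope relative to $\pi$. So we may assume that $\pi$ is a gerbe with finite étale inertia of constant order $r+1$. This order is invertible on $\mathcal Y$, since in positive characteristic the stabilizers of $\mathcal X$ are subgroups of linearly reductive groups.

The stack $\mathcal Y$ is quasi-affine over some $B\mathrm{GL}_{n,\mathbb Z}$. By noetherian approximation [Ry], the gerbe and the chart are pulled back from data of the same kind over a stack that is quasi-affine and of finite type over $B\mathrm{GL}_{n,\mathbb Z[1/(r+1)]}$. The notion of envelope and the proof of Lemma 5.4 are purely geometric and apply over such a stack. Since envelopes are stable under base change, we may assume that $\mathcal Y$ is noetherian with the resolution property.

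**A blow-up.** Embed $\mathcal Z$ as a closed substack of $\mathrm{Spec}\,\mathrm{Sym}\,\mathcal F$ for a coherent sheaf $\mathcal F$ on $\mathcal X$. Let $\mathcal W_0$ be its closure in $\mathbb P(\mathcal F\oplus\mathcal O)$.

Smooth-locally on $\mathcal Y$, over an affine scheme $U$, we have $\mathcal X=U\times BN$ and $\mathcal W_0=[W_0/N]$. Here $N$ is a finite group and $W_0$ is projective over $U$. For $g\in N\setminus\{1\}$ let $I_g$ be the ideal of the fixed scheme $W_0^g$.

These ideals cut out the relative inertia of $\mathcal W_0$ inside the pullback of the relative inertia of $\mathcal X$. So the family $(I_g)$ is intrinsic up to permutation. Hence
$$J=\prod_{g,g'\neq1}(I_g+I_{g'})$$
descends to an ideal on $\mathcal W_0$. It is the unit ideal on $\mathcal Z$, where the action is free. Let $\mathcal W$ be its blow-up, locally $[W/N]$.

On $W$, all the ideals $I_g\mathcal O_W$ and their pairwise sums are invertible. By Nakayama's lemma, the $r$ ideals $I_g\mathcal O_W$ are therefore totally ordered near each point. Let
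$$K_1\supseteq\dots\supseteq K_r$$
be this family arranged locally in order, with multiplicities. The $K_i$ are invertible ideals that do not depend on the labelling, so they descend to $\mathcal W$. They define a $\mathbb G_m^r$-torsor $\tau$ that is trivial on $\mathcal Z$. Let $\widetilde W\to W$ be its total space.

**The group $N$ acts freely on $\widetilde W$.** Suppose $g\ne1$ fixes a geometric point $w$ of $W$. On an invariant affine open of $W_0$, the ideal $I_g$ is generated by the functions $x-gx$. So some $y=x-gx$ spans the fibre at $w$ of the line bundle $I_g\mathcal O_W$.

Let $d$ be the order of $g$. Then $\sum_{n<d}g^ny=0$. If $g$ acted trivially on the fibre, we would get $dy=0$ there, which is impossible because $d$ is invertible. Near $w$ we have $I_g\mathcal O_W=K_i$ for some $i$. So $g$ acts nontrivially on the fibre of $K_i$, and fixes no point of $\widetilde W$ over $w$.

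**Conclusion.** The quotients $Z=\widetilde W/N$ and $M=W/N$ descend to $\mathcal Y$, and $\mathcal W=[Z/T]$ with $T=\mathbb G_m^r$. The morphism $M\to\mathcal Y$ is projective, because a power of a relatively ample bundle on $\mathcal W$ descends to $M$. The morphism $Z\to M$ is affine and $Z/\!/T=M$. The stabilizers of $T$ on $Z$ are images of subgroups of $N$, so they are finite. By Lemma 5.4 we have an envelope. $\square$

## 7. Proofs of Theorems A and B

We use Kirwan's partial desingularization [Ki], in the canonical form of [ER, Thm. 2.11]:

> Let a reductive group $N$ act on a smooth variety with a good quotient. Suppose the stable points (closed orbit and finite stabilizer) are dense. Blow up the locus where the stabilizer dimension is maximal, and delete the strict transform of its saturation. After finitely many such steps one obtains a smooth variety with finite stabilizers. It has a geometric good quotient that is projective over the original quotient. The stable locus is unchanged.

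The construction is canonical. So it is defined over $k$, and is equivariant for any acting group that contains $N$ as a normal subgroup.

Choose a faithful representation $V$ of $G$, of dimension $n$. The group $\Gamma=G\times \mathrm{GL}_n$ acts on $U=\mathrm{Isom}(V,k^n)$. The subgroup $N$ acts freely, with affine quotient. So $[U/\Gamma]\to B\Gamma$ is a chart for $B\Gamma\to B(\Gamma/N)$.

**Lemma 7.1.** *This chart has an envelope.*

*Proof.* Embed $U$ as a closed subvariety of a representation of $\Gamma$. Take its projective closure and resolve it equivariantly. The resulting smooth projective variety has an invariant ample effective divisor with complement $U$. Indeed, one takes a large multiple of the hyperplane at infinity minus a suitable exceptional divisor.

For this linearization, $U$ is a saturated open subset of the $N$-semistable locus and consists of stable points. Kirwan's construction gives a $\Gamma$-variety $Y_0\supset U$ on which $N$ has finite stabilizers and a projective geometric good quotient.

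Blow up further, away from $U$, to obtain a $\Gamma$-variety $Y$ in which $Y\setminus U=\bigcup_{i\le r}D_i$ is a normal crossings union of smooth invariant divisors. The map $Y\to Y_0$ is projective, and preimages of stable points are stable [MFK, Prop. 2.18]. So $Y$ also has a projective geometric good quotient $M=Y/N$.

Let $\widetilde Y\to Y$ be the torsor under $T=\mathbb G_m^r$ given by the bundles $\mathcal O(D_i)$. It is equivariantly trivial over $U$. We claim that $N$ acts freely on $\widetilde Y$; compare [RY].

Suppose $g\in N(\bar k)$ fixes a point over $y\in Y$. Then $g$ has finite order and acts trivially on the normal lines of the $D_i$ through $y$. The tangent space $T_yY$ surjects onto the sum of these lines, and hence so does $T_y(Y^g)=(T_yY)^g$. So the component of the smooth scheme $Y^g$ through $y$ lies in no $D_i$. It therefore meets $U$, which forces $g=1$.

Thus $Z=\widetilde Y/N$ is affine over $M$, with finite $T$-stabilizers and $Z/\!/T=M$. Moreover $[Y/\Gamma]=[Z/(\Gamma/N\times T)]$. By Lemma 5.4, $\mathcal W=[Y/\Gamma]$ is an envelope. $\square$

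**Proof of Theorem B.** Put $\mathcal X=\mathcal Y\times_{BQ}BG$ and pull back the dualizing datum of Proposition 3.2. Let $a:\mathcal Z\to\mathcal X$ be a chart with $b=\pi a$ affine.

The map $b^*b_*a^*V^\vee\to a^*V^\vee$ is surjective. By the resolution property, $a^*V$ is therefore a subbundle of $b^*\mathcal E$ for some vector bundle $\mathcal E$ on $\mathcal Y$. So $a$ factors through the smooth morphism $u:\mathcal U\to\mathcal X$, where $\mathcal U$ classifies subbundle inclusions $V\to\pi^*\mathcal E$. By (F3), every $a_\#F$ has the form $u_\#F'$.

Let $\mathrm{Gr}\to\mathcal Y$ be the Grassmannian of $n$-planes in $\mathcal E$. Then $\mathcal U\to\mathcal X\times_{\mathcal Y}\mathrm{Gr}$ is the base change of the chart of Lemma 7.1 along $\mathrm{Gr}\to BQ\times B\mathrm{GL}_n$. So it has an envelope over $\mathrm{Gr}$. Since $\mathrm{Gr}\to\mathcal Y$ is smooth and projective, $u$ is a chart with an envelope over $\mathcal Y$.

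By Proposition 5.3, $\mathrm{Ad}$ is invertible on generators. Both sides preserve colimits, so it is invertible on all free objects. $\square$

**Proof of Theorem A.** Invertibility is Proposition 3.2. Factor $f:BH\to BG$ as
$$BH\xrightarrow{\ d\ }BG\times BH\xrightarrow{\ \pi\ }BG .$$
Lemma 3.1, for $BG\to\mathrm{Spec}\,k$ and $h=f$, gives $d_\#E\simeq d_*(S_G\otimes E)$. The morphism $\pi$ is a base change of $BH\to \mathrm{Spec}\,k$, and $d$ is a chart for it. By Theorem B,
$$f_*(S_G\otimes E)\simeq\pi_*d_\#E\simeq\pi_\#(S_H\otimes d_\#E)\simeq f_\#(S_H\otimes E).$$
This is the Wirthmüller isomorphism.

It remains to compute the spheres. For finite $G$ we have $S_G\simeq\mathbf 1$ by §3. For $\mathbb G_m$, the object $\delta_\#\mathbf 1$ is the fibre of $\mathbf 1\to S^L$, where $L$ is a character with $\delta^*L$ trivial. Its dual is therefore
$$\Sigma S^{-L}\otimes\delta_\#\mathbf 1\simeq S^{-1,-1}\otimes\delta_\#\mathbf 1.$$
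So $S_{\mathbb G_m}\simeq S^{1,1}$, and taking products gives $S_T\simeq S^{r,r}$.

Now let $G$ be connected and split. The morphism $BT\to BB$ is an iterated affine bundle with a retraction, so pullback along it is an equivalence. The morphism $BB\to BG$ is smooth and projective. Thus $f:BT\to BG$ satisfies $f_\#\simeq f_*(S^{\mathfrak g/\mathfrak b}\otimes-)$. Passing to right adjoints shows that any invertible twist in such a formula is $\omega_f$. Hence $S_G|_T\otimes S_T^{-1}\simeq S^{\mathfrak g/\mathfrak b}$. $\square$

## 8. Proof of Theorem C

We filter by isotropy, as tom Dieck and Gepner–Heller do, using Luna's slice theorem [Lu].

Fix a reductive subgroup $H\subset G$. In this section $N=N_G(H)$, which is reductive, and $W=N/H$. Let $f:BN\to BG$ and $p:BN\to BW$ be the natural maps.

We twice use the following consequence of purity.

**(P)** If $Z\subset X$ is a smooth invariant closed subvariety with normal bundle $\nu$, then $Z_+\to X_+$ is an equivalence modulo $(X\setminus Z)_+$ and $(\nu\setminus0)_+$.

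Indeed, the composite $Z_+\to X_+\to \mathrm{Th}(\nu)$ is the zero section.

### Geometric fixed points

The functor $X\mapsto X^H$ preserves smoothness, fibre products, Nisnevich squares and affine bundles. It sends $S^V$ to $S^{V^H}$. By the universal property of $\mathrm{SH}$, it induces colimit-preserving symmetric monoidal functors
$$\Phi:\mathrm{SH}^G(Z)\to\mathrm{SH}^W(Z^H)$$
for $G$-varieties $Z$. They commute with smooth $\#$-pushforward, as one checks on generators. The same applies with $N$ in place of $G$, and $\Phi p^*\simeq\mathrm{id}$. Applying $\Phi$ to maps out of spectra with trivial action gives a natural map
$$\varphi:E^G\to(\Phi E)^W.$$

Let $\mathcal K\subset\mathrm{SH}^N(k)$ be the localizing ideal generated by the $X_+$ with $X^H=\emptyset$.

**Lemma 8.1.** *$\Phi$ induces an equivalence $\mathrm{SH}^N(k)/\mathcal K\simeq\mathrm{SH}^W(k)$.*

*Proof.* Clearly $\Phi$ kills $\mathcal K$. By (P), the monoidal transformation $X^H_+\to X_+$ is invertible modulo $\mathcal K$. By the universal property, $p^*\Phi\simeq\mathrm{id}$ modulo $\mathcal K$. Together with $\Phi p^*\simeq\mathrm{id}$ this proves the claim. $\square$

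### Families

A *family* $\mathcal F$ is a set of conjugacy classes of reductive subgroups of $G_{\bar k}$ that is closed under passing to reductive subgroups. An *$\mathcal F$-variety* is a $G$-variety with no $K$-fixed points for any reductive $K$ whose class is not in $\mathcal F$.

Let $\mathcal C_{\mathcal F}$ be the localizing ideal generated by the $\mathcal F$-varieties. By (F2) the affine ones suffice. By (F1) it contains every $\#$-pushforward from an $\mathcal F$-variety. By Lemma 2.1 it defines a finite localization, with idempotent triangle
$$e_{\mathcal F}\to\mathbf 1\to\tilde e_{\mathcal F}.$$
For the group $W$ and the trivial family, the ideal consists of the free spectra, and the idempotent is $\mathbf EW_+$.

**Lemma 8.2.** *Let $\mathcal F$ and $\mathcal F'=\mathcal F\sqcup\{(H)\}$ be families.*

1. *$\Phi e_{\mathcal F}=0$, and $\Phi e_{\mathcal F'}\simeq\mathbf EW_+$ over $\mathbf 1$.*
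2. *For $C\in\mathcal C_{\mathcal F'}$, the map $\varphi:(\tilde e_{\mathcal F}\otimes C)^G\to(\Phi C)^W$ is an equivalence.*

*Proof.* Let $X$ be an affine $\mathcal F'$-variety and put $Y=X^H$. We claim that $W$ acts freely on $Y$, and that $Z=G\times_NY\to X$ is a closed immersion.

This can be checked over $\bar k$ and étale-locally on $X/\!/G$. By the slice theorem we may assume $X=G\times_KD$, with $K$ reductive and $(K)\in\mathcal F'$. If $(K)\in\mathcal F$, then $Y$ is empty. Otherwise we may take $K=H$. Then $Y=W\times D^H$ and $Z=G\times_HD^H$, and the claim is clear.

Since $Z^H=X^H$, both $X\setminus Z$ and $\nu\setminus 0$ are $\mathcal F$-varieties. By (P),
$$Z_+\to X_+\ \text{ is an equivalence modulo }\mathcal C_{\mathcal F}.\tag{4}$$

(1) The functor $\Phi$ kills $\mathcal C_{\mathcal F}$. By the claim it sends $\mathcal C_{\mathcal F'}$ to free spectra. Conversely, for any free affine $W$-variety $Y$, the variety $G\times_NY$ is an $\mathcal F'$-variety with $H$-fixed points $Y$. Hence $Y_+\otimes\Phi\tilde e_{\mathcal F'}=0$. So $\Phi e_{\mathcal F'}\simeq\mathbf EW_+\otimes\Phi e_{\mathcal F'}\simeq\mathbf EW_+$.

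(2) Consider the compact $A$ such that
$$\mathrm{Map}_G(A,E)\to \mathrm{Map}_W(\Phi A,\Phi E)\tag{5}$$
is an equivalence for all $E$ with $E\simeq\tilde e_{\mathcal F}\otimes E$. By duality they form a thick tensor ideal. It contains the compact objects of $\mathcal C_{\mathcal F}$, for which both sides vanish.

Take $A=Z_+$ as above. By Lemma 8.1, the fibre of (5) is $\mathrm{Map}_N(Y_+,e_{\mathcal K}\otimes f^*E)$, where $e_{\mathcal K}$ is the idempotent of $\mathcal K$. This is a filtered colimit of terms
$$\mathrm{Map}_N(Y_+,R\otimes f^*E)\simeq\mathrm{Map}_G\big(f_\#(Y_+\otimes R^\vee),E\big),$$
with $R$ compact in $\mathcal K$. Then $R^\vee\in\mathcal K$ too. If $X'^H=\emptyset$, then $G\times_N(Y\times X')$ is an $\mathcal F$-variety, since its stabilizers are conjugate to proper subgroups of $H$. So $f_\#(Y_+\otimes R^\vee)\in\mathcal C_{\mathcal F}$, and all the terms vanish.

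By (4), the map (5) is thus an equivalence for every compact $A\in\mathcal C_{\mathcal F'}$. Take $E=\tilde e_{\mathcal F}$ and $A=A_0\otimes C^\vee$, where $A_0\in\mathrm{SH}(k)$ and $C\in\mathcal C_{\mathcal F'}$ are compact. This proves (2) for compact $C$. The general case follows by taking colimits. $\square$

### The splitting maps

**Lemma 8.3.** *For a free $W$-spectrum $B$, the map $\eta:B\to\Phi f_\#p^*B$ induced by the unit is an equivalence. There is a map $\mathrm{tr}:B^W\to(f_\#p^*B)^G$ with $\varphi\circ\mathrm{tr}\simeq\eta^W$.*

*Proof.* Put $O=G/N$, with base point $o$. Since $\mathfrak n/\mathfrak h=(\mathfrak g/\mathfrak h)^H$, we have $(\mathfrak g/\mathfrak n)^H=0$. So $O^H=\{o\}\sqcup O'$.

Accordingly, the geometric fixed point functor on $\mathrm{SH}^G(O)=\mathrm{SH}^N(k)$ has two components, $\Phi$ over $o$ and $\Phi'$ over $O'$. With $f':O'\to \mathrm{Spec}\,k$ we get
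$$\Phi f_\#\simeq\Phi\oplus f'_\#\Phi',$$
and the first summand is included by the unit. For a free $W$-variety $Y$, the fixed points $(G\times_NY)^H$ lie over $o$. So the monoidal functor $\Phi'p^*$ kills all free spectra. This proves the first claim.

The object $O_+$ is dualizable, so it has a Becker–Gottlieb transfer $\beta:\mathbf 1\to O_+$. Define $\mathrm{tr}$ as the adjoint of
$$B^W\xrightarrow{\ \beta\otimes1\ }O_+\otimes B^W\simeq f_\#p^*(B^W)\longrightarrow f_\#p^*B .$$
Here $B^W$ has trivial action, and the last map is induced by the counit.

The functor $\Phi$ preserves duals and diagonals. So $\Phi\beta$ is the transfer of $\{o\}\sqcup O'$, and its component at $o$ is the identity. The component at $O'$ contributes nothing, since $\Phi'p^*B=0$. $\square$

**Proof of Theorem C.** For each class $(H)$ put $B_H=\mathbf E(WH)_+\otimes\Sigma^\infty X^H$. The map $X^H\to X$ induces $f_\#p^*B_H\to\Sigma^\infty X$. If $(H)\in\mathcal F$, its source lies in $\mathcal C_{\mathcal F}$, so it lifts uniquely to $e_{\mathcal F}\otimes\Sigma^\infty X$. Composing with the maps $\mathrm{tr}$ gives
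$$\Theta_{\mathcal F}:\bigoplus_{(H)\in\mathcal F}B_H^{WH}\longrightarrow(e_{\mathcal F}\otimes\Sigma^\infty X)^G,$$
compatibly with inclusions of families.

Subconjugacy is a well-founded partial order on the classes. Extend it to a well-ordering. The initial segments are families, and we prove by transfinite induction that $\Theta_{\mathcal F}$ is invertible for each of them. The empty family is trivial. At limit stages both sides are filtered colimits of the earlier stages.

Let $\mathcal F'=\mathcal F\sqcup\{(H)\}$ be a successor stage. By Lemma 8.2, $\varphi$ identifies the cofibre of
$$(e_{\mathcal F}\otimes\Sigma^\infty X)^G\to(e_{\mathcal F'}\otimes\Sigma^\infty X)^G$$
with $B_H^{WH}$. By Lemma 8.3, the new summand maps to this cofibre by the identity. So $\Theta_{\mathcal F'}$ is invertible if $\Theta_{\mathcal F}$ is.

For the family of all classes we obtain $(\Sigma^\infty X)^G\simeq\bigoplus B_H^{WH}$. Theorem B identifies $B_H^{WH}$ with $(S_{WH}\otimes\Sigma^\infty X^H)_{hWH}$. $\square$

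**Proof of (1).** Each $W=T/H$ is a split torus, say of rank $c$. We have $S_W\simeq S^{c,c}$ and $\mathbf EW_+\simeq\mathrm{colim}_n(\mathbb A^n\setminus0)^c_+$. So the summand of $\mathbf 1^T$ indexed by $H$ is $S^{c,c}\otimes(\mathbb P^\infty)^c_+$.

Its bottom cell splits off. The other cells are $S^{c+2i,c+i}$ with $i\geq1$. By Morel's theorems [Mo], these have $\pi_{0,0}=0$, while $\pi_{0,0}S^{c,c}=K^{MW}_c(k)$. $\square$
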